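\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\bsi}{\boldsymbol{\sigma}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\KL}{\operatorname{KL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{hypothesis}[thm]{Hypothesis}

\title{Homogenization of stable-like operators\\ with general random spectral measures}
\author{Claude}
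\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quenched invariance principle for stable-like processes of index $\al\in(0,2)$ in non-divergence form, whose jump kernel in polar coordinates is $r^{-1-\al}dr\,\si(t,x;d\theta)$. The spectral measure $\si$ is a stationary and ergodic random field, bounded and uniformly non-degenerate. It may be singular, non-symmetric, time dependent and merely measurable in $(t,x)$. The limit is the $\al$-stable process whose spectral measure is the average of $\si$ against a strictly positive invariant density. Well-posedness of the martingale problem is not assumed. We show that it holds for every continuous field, and that Markovian solutions exist for every measurable one. The invariance principle was known for continuous, static kernels of the form $\langle a(x)z,z\rangle|z|^{-d-2-\al}$, to which the available Aleksandrov--Bakelman--Pucci estimate applies. Our main step is an estimate of this type, in $L^p$, for general non-degenerate spectral measures.
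\end{abstract}

\section{Introduction}

This paper concerns the large scale behavior of jump processes in a random environment that determines the rate and the directions of the jumps. Fix $d\ge1$, $\al\in(0,2)$ and $0<\lambda\le\Lambda$, and let $\bS$ be the unit sphere of $\R^d$. For a finite Borel measure $\si$ on $\bS$ and $u\in C_b^2(\R^d)$ put
\begin{equation}\label{L}
\begin{split}
L_\si u(x)&:=\int_{\bS}D_\theta u(x)\,\si(d\theta),\\
D_\theta u(x)&:=\int_0^\infty\big[u(x+r\theta)-u(x)-\chi(r)\,r\theta\cdot\nabla u(x)\big]\frac{dr}{r^{1+\al}},
\end{split}
\end{equation}
where $\chi=0$ if $\al<1$, $\chi=1_{(0,1]}$ if $\al=1$, and $\chi=1$ if $\al>1$. Let $\cS$ be the set of those $\si$ that satisfy, for all $e\in\bS$,
\begin{gather}
\si(\bS)\le\Lambda,\qquad \int_{\bS}(\theta\cdot e)^2\,\si(d\theta)\ge\lambda,\label{ND}\\
\int_{\bS}\theta\,\si(d\theta)=0\quad\text{if }\al=1,\qquad
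\int_{\bS}(\theta\cdot e)_+\,\si(d\theta)\ge\frac\lambda2\quad\text{if }\al<1.\label{NS}
\end{gather}
Up to the values of the constants, \eqref{ND} says that the real part of the Fourier symbol of $-L_\si$ is comparable to $|\xi|^\al$. For a symmetric $\si$, condition \eqref{NS} follows from \eqref{ND}.

By a \emph{field} we mean a Borel map $\R\times\R^d\to\cS$, where $\cS$ carries the weak topology. Let $\Om$ be the space of fields, with the shifts $\tau_{s,y}\om(t,x):=\om(s+t,y+x)$, see Section \ref{s.Om}. We make one assumption.

\begin{hypothesis}\label{H}
The law $\mu$ of the environment is a Borel probability measure on $\Om$ that is invariant and ergodic under the group $(\tau_{s,y})_{(s,y)\in\R^{1+d}}$.
\end{hypothesis}

This covers time independent fields that are stationary and ergodic in space.

The motion in the environment $\om$ is a solution of the martingale problem for $L_{\om(t,x)}$ on the Skorokhod space $\cD$, with the canonical process $(X_t)_{t\ge0}$. A measurable family $(\bP^\om)_{\om\in\Om}$ of solutions starting at the origin is called \emph{Markovian} if it makes the environment seen from the particle, $\tau_{t,X_t}\om$, a Markov process, see Section \ref{s.env}. The solution $\bP^{x;\om}$ starting at $x$ is then the law of $x+X$ under $\bP^{\tau_{0,x}\om}$. We write $\bP_\eps^{x;\om}$ for the law of $(\eps X_{t/\eps^\al})_{t\ge0}$ under $\bP^{x/\eps;\om}$, and $\bsi(\om)$ for the value of $\om$ at $(0,0)$.

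\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] A Markovian family exists. If $\om$ is continuous, then its martingale problem is well-posed.
\item[(ii)] Assume Hypothesis \ref{H} and take any Markovian family. There is a strictly positive density $\Phi_*$ with respect to $\mu$ such that, for $\mu$-a.e.\ $\om$, the following holds. Whenever $x_\eps\to x$ in $\R^d$, the laws $\bP_\eps^{x_\eps;\om}$ converge weakly in $\cD$, as $\eps\downarrow0$, to the law of the $\al$-stable process starting at $x$ with the generator $L_{\bar\si}$, where
\[
\bar\si:=\int_\Om\bsi(\om)\,\Phi_*(\om)\,\mu(d\om)\in\cS.
\]
Moreover $\|\Phi_*\|_{L^{1+\delta}(\mu)}\le C$, with $\delta,C>0$ depending only on $d,\al,\lambda,\Lambda$.
\end{enumerate}
\end{thm}

The theorem applies, for instance, to all kernels $K(t,x,z/|z|)|z|^{-d-\al}$ with $K$ measurable, even in the last variable, and bounded above and away from zero. It also applies to equations $dX_t=A(t,X_{t-})\,dZ_t$, where $Z$ has independent symmetric $\al$-stable coordinates and $A$, $A^{-1}$ are bounded.

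In analytic terms, let $\om$ be continuous and time independent, and let $f\in C_b(\R^d)$. Then $u_\eps(t,x)=\E^{x;\om}_\eps f(X_t)$ is the probabilistic solution of
\[
\partial_tu_\eps=L_{\om(x/\eps)}u_\eps,\qquad u_\eps(0,\cdot)=f.
\]
For $\mu$-a.e.\ $\om$ it converges, locally uniformly in $x$, to the solution of $\partial_t\bar u=L_{\bar\si}\bar u$, $\bar u(0,\cdot)=f$.

Theorem \ref{main} rests on a deterministic estimate of Aleksandrov--Bakelman--Pucci (ABP) type, which we state in Krylov's probabilistic form.

\begin{thm}\label{ABP}
There exist $p\in(1,\infty)$ and $C>0$, depending only on $d,\al,\lambda,\Lambda$, such that every solution of the martingale problem, for any field and any initial law, satisfies
\begin{equation}\label{Kry}
\E\int_0^1|f(t,X_t)|\,dt\le C\|f\|_{L^p((0,1)\times\R^d)}\qquad\text{for all Borel }f.
\end{equation}
\end{thm}

\subsection*{Context}

For diffusions in non-divergence form the invariance principle is due to Papanicolaou and Varadhan \cite{PV}, who obtained the invariant density from the classical ABP estimate. For jump processes, homogenization has been proved in models with an explicit invariant measure \cite{CCKW1,RV}, and for balanced long range walks with independent jump rates \cite{CCKW2}.

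The work closest to ours is that of Klimsiak, Komorowski and Marino \cite{KKM}. They prove the quenched invariance principle for the kernels
\begin{equation}\label{quad}
\langle a(x)z,z\rangle\,|z|^{-d-2-\al},\qquad a(x)\ge0,\quad\|a(x)\|\le\Lambda,\quad\operatorname{Tr}a(x)\ge\lambda,
\end{equation}
assuming that $a$ is continuous and that the martingale problem is well-posed. The spectral measures $\langle a\theta,\theta\rangle d\theta$ form a finite dimensional subfamily of $\cS$ (with other values of $\lambda,\Lambda$). Thus Theorem \ref{main} contains their theorem and shows that its well-posedness hypothesis always holds. Schwab \cite{Sch} homogenized fully nonlinear Dirichlet problems built from the kernels \eqref{quad}. For general homogeneous kernels comparable to $|z|^{-d-\al}$ his result is conditional on a conjectured ABP-type comparison principle.

Both papers are confined to \eqref{quad} because this is the class covered by the ABP estimate of Guillen and Schwab \cite{GS}; see also \cite[Remark 1.4]{CCKW2}. Recently Jiang and Xu \cite{JX} showed that no $L^p$ estimate of ABP type holds for general kernels comparable to $|z|^{-d-\al}$. Their kernel is not homogeneous in $z$. Theorem \ref{ABP} and Corollary \ref{cor} show that homogeneity is enough to restore the estimate, even for singular kernels. Homogeneity cannot simply be dropped from Theorem \ref{main} either, since the L\'evy process with the kernel $(2+\sin\log|z|)|z|^{-d-\al}$ has no scaling limit. Uniqueness for stable-like martingale problems, under structural or quantitative continuity assumptions, was studied in \cite{BC,BT,CZ}, among others.

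Two questions remain open. We do not know whether the second condition in \eqref{NS}, which matters only for non-symmetric kernels with $\al<1$, can be removed from Theorem \ref{main}(ii). It is used only in Appendix \ref{a.irr}. Also, for discontinuous fields we do not claim that $\Phi_*$ is the same for all Markovian families.

\subsection*{On the method of proof. Plan of the paper}

Section \ref{s.setup} introduces the setting and reduces homogenization to the existence of an ergodic invariant measure for the environment process that is equivalent to $\mu$. This is the scheme of \cite{PV,KKM}. Section \ref{s.inv} constructs the measure from Theorem \ref{ABP}.

The main work, the proof of Theorem \ref{ABP}, is done in Section \ref{s.abp}. We observe the position of the particle with noise of size $2^{-k}$. The gain of entropy from one scale to the next is controlled by the information gained about the direction of the jumps. By homogeneity the same direction variable serves at all scales, so this information is summable in $k$. For second order operators, bounding the entropy of an adjoint solution by the dissipation of its averaged coefficients along a smoothing flow is the method of the recent kinetic Aleksandrov estimate. See \cite{LMMNSZ}, whose authors attribute it to the AI system Astra, and \cite{HZ}. The new difficulty here comes from jumps much longer than the scale of observation. They depend on the direction at an arbitrarily fine resolution, and their law may be singular. In Lemma \ref{l.long} we use part of the noise to blur the direction, and show that such jumps cost only a power of the logarithm of their relative length.

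Appendix \ref{a.irr} proves irreducibility. Appendices \ref{a.sel} and \ref{a.uni} prove Theorem \ref{main}(i), adapting Krylov's selection method and the perturbation method of Stroock and Varadhan.

\section{Setting and notation}\label{s.setup}

\subsection{Conventions}

Unless indicated otherwise, $c,C>0$ denote constants depending only on $d,\al,\lambda,\Lambda$. We write $|E|$ for the Lebesgue measure of a set $E$ and $B(y,r)$ for an open ball. For $z=(s,y)\in\R^{1+d}$ let
\[
Q_\rho(z):=(s-\rho^\al,s+\rho^\al)\times\big(y+(-\rho,\rho)^d\big).
\]
These cylinders are the balls of a doubling quasi-metric, so the Vitali covering lemma and the Lebesgue density theorem apply to them.

\subsection{The space of environments}\label{s.Om}

The set $\cS$ is convex, compact and metrizable. In $\Om$ we identify fields that agree a.e., and we use the topology of local convergence in measure. Then $\Om$ is Polish and $(z,\om)\mapsto\tau_z\om$ is continuous. Let $\bsi(\om)$ be the limit of the averages of $\om$ over the balls $B(0,1/n)\subset\R^{1+d}$ if it exists, and a fixed element of $\cS$ otherwise. For every $\om$ we have $\bsi(\tau_z\om)=\om(z)$ for a.e.\ $z$.

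By the multiparameter ergodic theorem of Dunford and Zygmund \cite[Chapter 6]{Kre}, the averages of a bounded stationary ergodic field over boxes with a vertex at the origin converge a.s.\ to its mean, as all the sides tend to infinity. Hence, for a bounded Borel $G\colon\Om\to\R$, for $\mu$-a.e.\ $\om$ and all $v\in L^1(\R^{1+d})$,
\begin{equation}\label{erg}
\lim_{R\to\infty}\iint G(\tau_{R^\al t,Rx}\om)\,v(t,x)\,dx\,dt=\int_\Om G\,d\mu\iint v\,dx\,dt.
\end{equation}

\subsection{Stable-like processes}

A probability measure $\bP$ on $\cD$ \emph{solves the martingale problem} for a field $\om$ if
\[
f(X_t)-\int_0^tL_{\om(s,X_s)}f(X_s)\,ds
\]
is a martingale in the natural filtration $(\cF_t)$ for all $f\in C_c^\infty(\R^d)$. By approximation this extends to $f\in C_b^2(\R^d)$ and, with the additional term $\partial_sf$, to time dependent test functions. The problem is \emph{well-posed} if it has exactly one solution for each initial law. We use three standard properties.
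\begin{enumerate}
\item[(P1)] If $X$ is a solution for $\om$, then $R^{-1}(X_{R^\al t}-y)$ is a solution for the field $\om(R^\al t,y+Rx)$. For $\al=1$ this uses \eqref{NS}.
\item[(P2)] If $S$ is a stopping time, then a.s.\ on $\{S<\infty\}$ the conditional law of $X_{S+\cdot}$ given $\cF_S$ is a solution for $\tau_{S,0}\om$. Conversely, solutions can be concatenated at a fixed time. See \cite[Section 6.1]{SV}; the proofs are the same for c\`adl\`ag paths.
\item[(P3)] $\bP(\sup_{s\le t}|X_s-X_0|\ge\rho)\le Ct\rho^{-\al}$. This follows by optional stopping, applied to a smooth cut-off function at scale $\rho$.
\end{enumerate}
By (P2), (P3) and Aldous' criterion, the solutions starting at $0$, for all fields together, form a tight set.

In the rest of this section and in Section \ref{s.inv} we take Theorem \ref{ABP} for granted. Its proof uses only (P1)--(P3). It shows that solutions spend no time in null sets, so they do not depend on the representative of $\om\in\Om$.

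Let $w(x):=(1+|x|)^{-d-1}$, $N:=1+2(d+1)/\al$ and $p_*:=Np$. If $X_0=0$, then (P3) gives $\E\, w(X_t)^{-1/(N-1)}=\E(1+|X_t|)^{\al/2}\le C$ for $t\le1$. H\"older's inequality and \eqref{Kry} yield
\begin{equation}\label{Kw}
\E\int_0^1|f(t,X_t)|\,dt\le C\Big(\E\int_0^1|f(t,X_t)|^Nw(X_t)\,dt\Big)^{1/N}\le C\Big(\int_0^1\!\!\int_{\R^d}|f|^{p_*}w\,dx\,dt\Big)^{1/p_*}.
\end{equation}

\subsection{The environment process}\label{s.env}

Let $\eta_t:=\tau_{t,X_t}\om$. A \emph{Markovian family} is a Borel map $\om\mapsto\bP^\om$ such that $\bP^\om$ is a solution for $\om$ starting at $0$, and
\[
\E^\om[F(\eta_{s+t})\mid\cF_s]=\fP_tF(\eta_s),\qquad\text{where }\ \fP_tF(\om):=\E^\om F(\eta_t),
\]
for all $s,t\ge0$ and bounded Borel $F$. Such families are constructed in Appendix \ref{a.sel}. We fix one of them. By (P1) and \eqref{Kw}, for all $\om\in\Om$, $R>0$ and Borel $G\ge0$,
\begin{equation}\label{Kenv}
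\frac1{R^\al}\int_0^{R^\al}\fP_sG(\om)\,ds\le C\Big(\int_0^1\!\!\int_{\R^d}G^{p_*}(\tau_{R^\al t,Rx}\om)\,w(x)\,dx\,dt\Big)^{1/p_*}.
\end{equation}

\subsection{Homogenization from an invariant measure}

\begin{thm}\label{t.hom}
Suppose that $(\fP_t)$ has an ergodic invariant probability measure $\mu_*$ equivalent to $\mu$. Then the convergence in Theorem \ref{main}(ii) holds with $\bar\si=\int\bsi\,d\mu_*$.
\end{thm}

\begin{proof}
For a bounded Borel $F$ let
\[
h_T(\om):=\E^\om\Big|\frac1T\int_0^TF(\eta_s)\,ds-\int_\Om F\,d\mu_*\Big|.
\]
By Birkhoff's theorem $h_T\to0$ $\mu_*$-a.s., hence $\mu$-a.s.\ and in $L^{p_*}(\mu)$. Replacing $F(\eta_s)$ by its average over $[s,s+T]$ and using the Markov property, we get
\[
h_{R^\al}\le\frac{2T\|F\|_\infty}{R^\al}+\frac1{R^\al}\int_0^{R^\al}\fP_sh_T\,ds.
\]
Apply \eqref{Kenv} at $\tau_{0,y}\om$, where $|y|\le bR$, and note that $w(x-y/R)\le C_bw(x)$. By \eqref{erg}, for $\mu$-a.e.\ $\om$ and all positive integers $b,T$,
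\begin{equation}\label{LLN}
\limsup_{R\to\infty}\sup_{|y|\le bR}h_{R^\al}(\tau_{0,y}\om)\le C_b\|h_T\|_{L^{p_*}(\mu)}.
\end{equation}
Letting $T\to\infty$, we see that the left-hand side vanishes.

Define the symbol $q_\si$ by $L_\si e^{i\xi\cdot x}=-q_\si(\xi)e^{i\xi\cdot x}$. It is linear in $\si$ and positively homogeneous of degree $\al$ in $\xi$. Fix $\om$ for which the left-hand side of \eqref{LLN} vanishes for all the functions $F_\xi:=q_{\bsi(\cdot)}(\xi)$, $\xi\in\mathbb Q^d$. We work under $\bP^{\om_\eps}$, where $\om_\eps:=\tau_{0,x_\eps/\eps}\om$. Put
\[
X^\eps_t:=\eps X_{t/\eps^\al},\qquad A^\eps_t:=\eps^\al\int_0^{t/\eps^\al}F_\xi(\eta_s)\,ds.
\]
The process $\exp(i\xi\cdot X^\eps_t+A^\eps_t)$ is a martingale, $|A_t^\eps|\le Ct|\xi|^\al$, and $A^\eps_t-tq_{\bar\si}(\xi)\to0$ in $L^1$ for each $t$. Consequently, for $s<t$,
\[
\E^{\om_\eps}\Big|\E^{\om_\eps}\big[e^{i\xi\cdot(X_t^\eps-X_s^\eps)}\bigm|\cF_{s/\eps^\al}\big]-e^{-(t-s)q_{\bar\si}(\xi)}\Big|\longrightarrow0.
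\]
By induction, the joint characteristic functions of the increments of $X^\eps$ converge at rational arguments to those of the L\'evy process with the symbol $q_{\bar\si}$. The laws of $X^\eps$ are tight by (P1). Since $\bP_\eps^{x_\eps;\om}$ is the law of $x_\eps+X^\eps$, the theorem follows.
\end{proof}

\section{An ergodic invariant measure for the environment process}\label{s.inv}

Together with Theorem \ref{t.hom}, the next result proves Theorem \ref{main}(ii).

\begin{thm}\label{t.inv}
Let $p_*'=p_*/(p_*-1)$. There is a density $\Phi_*$ with respect to $\mu$ such that:
\begin{enumerate}
\item $\|\Phi_*\|_{L^{p_*'}(\mu)}\le C$;
\item the measure $d\mu_*=\Phi_*d\mu$ is invariant under $(\fP_t)$;
\item $\Phi_*>0$ $\mu$-a.s., and $\mu_*$ is ergodic.
\end{enumerate}
\end{thm}

\begin{proof}
Define probability measures $\mu_R$ by $\int G\,d\mu_R=R^{-\al}\int_0^{R^\al}\!\int\fP_sG\,d\mu\,ds$. We integrate \eqref{Kenv} with respect to $\mu$. Jensen's inequality and stationarity give
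\[
\int_\Om G\,d\mu_R\le C\|G\|_{L^{p_*}(\mu)},\qquad G\ge0.
\]
Thus the measures $\mu_R$ have densities bounded in $L^{p_*'}(\mu)$. Let $\Phi_*$ be a weak limit of these densities along a sequence $R\to\infty$. It is again a density. For bounded $G$ the semigroup property gives $|\int(\fP_tG-G)\,d\mu_R|\le2tR^{-\al}\|G\|_\infty$, so $\mu_*$ is invariant.

Let $E\subset\Om$ be Borel with $\mu(E)>0$. By \eqref{erg}, for $\mu$-a.e.\ $\om$ the set $\{(t,x):t>0,\ \tau_{t,x}\om\in E\}$ has positive Lebesgue measure. Proposition \ref{p.irr} then gives
\begin{equation}\label{pos}
\int_0^\infty e^{-t}\,\fP_t1_E\,dt>0\qquad\mu\text{-a.s.}
\end{equation}
Integrating against the invariant measure $\mu_*$, we get $\mu_*(E)>0$. Hence $\Phi_*>0$ a.s. If in addition $\fP_t1_E=1_E$ a.s.\ for all $t$, then \eqref{pos} shows that $E$ has full measure. This is ergodicity.
\end{proof}

\section{The Aleksandrov--Bakelman--Pucci estimate}\label{s.abp}

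\subsection{An entropy inequality}

Functions on $\T^d=\R^d/\mathbb Z^d$ are identified with periodic functions on $\R^d$. For probability densities on $\T^d$ let
\[
H(\rho):=\int_{\T^d}\rho\log\rho\ge0,\qquad \KL(\rho\,\|\,\rho'):=\int_{\T^d}\rho\log\frac\rho{\rho'}\ge0.
\]
Neither quantity increases when the densities are convolved with the same probability measure. For this and other basic facts on entropy and mutual information see \cite{CT}.

Let $(Z,\Theta)$ be a random element of $\T^d\times(\bS\cup\{0\})$ such that
\begin{equation}\label{ZT}
\E[(\Theta\cdot e)^2\mid Z]\ge\lambda/\Lambda\quad\text{for all }e\in\bS,\qquad\E[\Theta\mid Z]=0\quad\text{if }\al=1.
\end{equation}
Let $\psi(x)=c\exp(-\sqrt{1+|x|^2})$ be normalized to be a probability density on $\R^d$. It satisfies
\begin{equation}\label{psi}
|\nabla\psi|\le\psi,\qquad|\nabla^n\psi|\le C_n\psi,\qquad\psi(x+y)\le e^{|y|}\psi(x).
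\end{equation}
Let $\zeta',\zeta_0,\zeta_1,\dots$ be independent, with the density $\psi$, and independent of $(Z,\Theta)$. For $k\ge0$ put
\[
\ell_k:=2^{-k},\qquad\psi_k:=\ell_k^{-d}\psi(\cdot/\ell_k),\qquad Y_k:=Z+\sum_{j\ge k}\ell_j\zeta_j\in\T^d.
\]
Denote by $m_k$ the density of $Y_k$, and let $H_k:=H(m_k)$. Since $m_k=\psi_k*m_{k+1}$, the function $m_k$ is smooth and positive, and
\begin{equation}\label{crude}
|\nabla\log m_k|\le\ell_k^{-1},\qquad 0\le H_k\le\log\|m_k\|_\infty\le C(k+1).
\end{equation}
With the convention $D_0=0$, the key inequality reads as follows.

\begin{proposition}\label{p.ent}
Under \eqref{ZT}, for every $n\ge1$,
\[
\sum_{k=1}^n\ell_k^\al\,\E\big[D_\Theta\log m_k(Y_k)\big]\le C-cH_{n+1}.
\]
\end{proposition}

The proof occupies Sections \ref{s.inc} and \ref{s.jumps}.

\subsection{Increments between consecutive scales}\label{s.inc}

Let
\[
\Delta_k:=H_{k+1}-H_k\ge0,\qquad I_k:=\ell_k^2\int_{\T^d}\frac{|\nabla m_k|^2}{m_k}\le1,
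\]
\[
e_k(x):=\int_{\R^d}\psi_k(x-y)\big(\sqrt{m_{k+1}(y)}-\sqrt{m_k(x)}\big)^2dy.
\]
Note that $\sum_{k=0}^n\Delta_k\le H_{n+1}$.

\begin{lemma}\label{l.m}
We have $\int_{\T^d}e_k\le\Delta_k$. For $n\ge1$ and $|y|\le A\ell_k$,
\begin{equation}\label{der}
\ell_k^n|\nabla^nm_k(x+y)|\le C_{n,A}\sqrt{m_k(x)e_k(x)}.
\end{equation}
Moreover $I_k\le C\Delta_k$ and $\Delta_k\le CI_{k+1}\le C$.
\end{lemma}

\begin{proof}
For $u,v>0$ we have the elementary bounds
\begin{equation}\label{elem}
(\sqrt u-\sqrt v)^2\le u\log\frac uv-u+v\le C\Big(1+\Big|\log\frac uv\Big|\Big)(\sqrt u-\sqrt v)^2.
\end{equation}
Let $\tilde m:=m_{k+1}(\cdot-\ell_k\zeta_k)$. Then $\E\tilde m=m_k$ and $\Delta_k=\E\KL(\tilde m\,\|\,m_k)$. The lower bound in \eqref{elem} gives the first claim.

Since $\nabla^n\psi_k$ has integral zero,
\[
\nabla^nm_k(x+y)=\int_{\R^d}\nabla^n\psi_k(x+y-y')\big(m_{k+1}(y')-m_k(x)\big)dy'.
\]
Now \eqref{der} follows from \eqref{psi} and the Cauchy--Schwarz inequality, because
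\[
\int_{\R^d}\psi_k(x-y')\big(\sqrt{m_{k+1}(y')}+\sqrt{m_k(x)}\big)^2dy'\le4m_k(x).
\]
The case $n=1$, $y=0$ gives $I_k\le C\Delta_k$.

Finally, $\E\KL(\tilde m\,\|\,m_{k+1})=\Delta_k+\KL(m_k\,\|\,m_{k+1})\ge\Delta_k$. By \eqref{crude}, $|\log(\tilde m/m_{k+1})|\le2|\zeta_k|$. Also
\[
\|\sqrt{\tilde m}-\sqrt{m_{k+1}}\|_2^2\le\ell_k^2|\zeta_k|^2\,\|\nabla\sqrt{m_{k+1}}\|_2^2=|\zeta_k|^2I_{k+1}.
\]
The upper bound in \eqref{elem} yields $\Delta_k\le CI_{k+1}$.
\end{proof}

Next we measure what the observations reveal about $\Theta$. Let $\mathbb H$ be the Sobolev space $W^{d,2}(B(0,1))$. It embeds into the continuous functions on the closed ball. So the probability measures on that ball form a bounded subset of the dual Hilbert space $\mathbb H^*$, whose norm we denote by $\|\cdot\|_*$. Let $\kappa_k(x)\in\mathbb H^*$ be the conditional law of $\Theta$ given $Y_k=x$. It satisfies $m_k\kappa_k=\psi_k*(m_{k+1}\kappa_{k+1})$ and is smooth in $x$. Put
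\[
V_k:=\E\|\kappa_{k+1}(Y_{k+1})-\kappa_k(Y_k)\|_*^2,\qquad M_k:=\ell_k\,\E[\Theta\cdot\nabla\log m_k(Y_k)],
\]
\[
R_k:=\sqrt{\Delta_kV_k}+|M_k|.
\]
If $\al=1$, then $M_k=0$ by \eqref{ZT}.

\begin{lemma}\label{l.kappa}
We have
\begin{equation}\label{kap}
\ell_k^2\int_{\T^d}m_k\|\nabla\kappa_k\|_*^2\le CV_k,\qquad\sum_{k=0}^nR_k\le C\big(1+\sqrt{H_{n+1}}\big).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the quotient that defines $\kappa_k$, we find
\[
\nabla\kappa_k(x)=\frac1{m_k(x)}\int_{\R^d}\nabla\psi_k(x-y)\,m_{k+1}(y)\big(\kappa_{k+1}(y)-\kappa_k(x)\big)dy.
\]
By \eqref{psi}, $\ell_k\|\nabla\kappa_k(x)\|_*\le C\,\E[\|\kappa_{k+1}(Y_{k+1})-\kappa_k(Y_k)\|_*\mid Y_k=x]$. This gives the first bound.

The variables $\zeta_0,\dots,\zeta_{k-1}$ are independent of $(\Theta,Y_k)$. Hence $\kappa_k(Y_k)=\E[\delta_\Theta\mid Y_0,\dots,Y_k]$ is a bounded martingale in $\mathbb H^*$, and
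\begin{equation}\label{budget}
\sum_{k\ge0}V_k\le C.
\end{equation}
Let $s_k:=\nabla\log m_k(Y_k)$ and $b_k:=\E[\Theta\mid Y_k]$. From $\nabla m_k=\psi_k*\nabla m_{k+1}$ we get $\E[s_{k+1}\mid Y_k]=s_k$. The coordinate functions belong to $\mathbb H$, so $\E|b_{k+1}-b_k|^2\le CV_k$. Therefore
\[
\big|M_{k+1}-\tfrac12M_k\big|=\ell_{k+1}\big|\E[(b_{k+1}-b_k)\cdot s_{k+1}]\big|\le C\sqrt{V_kI_{k+1}}\le C\sqrt{V_k\Delta_{k+1}}.
\]
As $|M_0|\le1$, it follows that $\sum_{k\le n}|M_k|\le2+C\sum_{k<n}\sqrt{V_k\Delta_{k+1}}$. The second bound now follows from \eqref{budget} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Short and long jumps}\label{s.jumps}

Let $\Gamma(u):=u-1-\log u\ge0$. The effect of a jump of length $a\ell_k$ is described by
\[
U_k(a):=\frac{m_k(Y_k+a\ell_k\Theta)}{m_k(Y_k)},\qquad K_k(a):=\E\log U_k(a),\qquad G_k(a):=\E\,\Gamma(U_k(a))\ge0.
\]

\begin{lemma}[Short jumps]\label{l.short}
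For $0<a\le A$ and $k\ge0$,
\begin{equation}\label{short}
K_k(a)\le aM_k-G_k(a)+C_A\,a^2\sqrt{\Delta_kV_k}.
\end{equation}
For $0<a\le1$ and $k\ge1$,
\begin{equation}\label{coer}
G_k(a)\ge ca^2\Delta_{k-1}-Ca^4\Delta_k.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=a\ell_k$ and $g_{i,s,x}(\theta):=\theta_i\,\theta\cdot\nabla m_k(x+s\theta)$. By Taylor's formula and an integration by parts in $x$,
\begin{align*}
K_k(a)+G_k(a)-aM_k&=\int_{\T^d}\!\int\big[m_k(x+r\theta)-m_k(x)-r\theta\cdot\nabla m_k(x)\big]\kappa_k(x,d\theta)\,dx\\
&=-\sum_{i=1}^d\int_0^r(r-s)\int_{\T^d}\langle\partial_i\kappa_k(x),g_{i,s,x}\rangle\,dx\,ds.
\end{align*}
For $s\le A\ell_k$, \eqref{der} gives $\|g_{i,s,x}\|_{\mathbb H}\le C_A\ell_k^{-1}\sqrt{m_k(x)e_k(x)}$. So \eqref{short} follows from the Cauchy--Schwarz inequality, \eqref{kap} and $\int e_k\le\Delta_k$.

If $a\le1$, then $|\log U_k(a)|\le1$, so $\Gamma(U_k(a))\ge c(U_k(a)-1)^2$. By \eqref{der} with $n=2$,
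\[
\big|U_k(a)-1-a\ell_k\Theta\cdot\nabla\log m_k(Y_k)\big|\le Ca^2\sqrt{e_k(Y_k)/m_k(Y_k)}.
\]
The first condition in \eqref{ZT} holds with $Y_k$ in place of $Z$, because the noise is independent of $(Z,\Theta)$. Hence $G_k(a)\ge ca^2I_k-Ca^4\Delta_k$, and Lemma \ref{l.m} gives \eqref{coer}.
\end{proof}

The constant $C_A$ grows exponentially in $A$, so \eqref{short} cannot be integrated against the tail of the L\'evy measure. The next lemma replaces it there.

\begin{lemma}[Long jumps]\label{l.long}
For all $a>1$ and $n\ge1$,
\[
\sum_{k=1}^nK_k(a)\le H_{n+1}+C\big(1+\sqrt{H_{n+1}}\big)+C\log^2(2+a).
\]
\end{lemma}

\begin{proof}
Consider the blurred direction $W:=a\Theta+\zeta'$, which does not depend on $k$. Let $\rho_l^W$ be the conditional density of $Y_l$ given $W$. Then $\rho_l^W=\psi_l*\rho^W_{l+1}$, and
\[
J_l:=\E H(\rho_l^W)-H_l
\]
is the mutual information of $Y_l$ and $W$. These two variables are conditionally independent given $\Theta$. So $J_l$ is at most the mutual information of $\Theta$ and $W$, which is the differential entropy of $W$ minus that of $\zeta'$. We have $\E|W|^2\le C(1+a^2)$, and Gaussian laws maximize the differential entropy for a given second moment. Therefore
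\begin{equation}\label{J}
0\le J_l\le C\log(2+a),\qquad l\ge0.
\end{equation}

Choose $j\ge1$ with $2^{j-1}<a\le2^j$. We claim that for $k\ge j$ and $i:=k-j$,
\begin{equation}\label{step}
K_k(a)\le K_i(2^{-j}a)+\Delta_k+J_{k+1}-J_i.
\end{equation}
Let $\varphi:=\psi_i*\dots*\psi_{k-1}$. This is the even density of $\sum_{l=i}^{k-1}\ell_l\zeta_l$, which is independent of $(Y_k,\Theta)$, and $m_i=\varphi*m_k$. Put $f:=\log m_k-\varphi*\log m_i$. Since $a\ell_k=2^{-j}a\ell_i$,
\begin{equation}\label{f1}
\E f(Y_k+a\ell_k\Theta)=K_k(a)+H_k-K_i(2^{-j}a)-H_i.
\end{equation}
For any bounded probability density $\rho$ on $\T^d$,
\[
H(\rho)-H(\varphi*\rho)-\int f\rho=\KL(\rho\,\|\,m_k)-\KL(\varphi*\rho\,\|\,\varphi*m_k)\ge0.
\]
Apply this to the translates of $\rho$, and use $H(\varphi*\rho)\ge H(\varphi*\psi_k*\rho)$. We obtain
\begin{equation}\label{f2}
\int_{\T^d}f(x+y)\rho(x)\,dx\le H(\rho)-H(\varphi*\psi_k*\rho),\qquad y\in\R^d.
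\end{equation}
Now $Y_k+a\ell_k\Theta=Y_{k+1}+\ell_k(a\Theta+\zeta_k)$ has the same law as $Y_{k+1}+\ell_kW$. Condition on $W$ and use \eqref{f2} with $\rho=\rho^W_{k+1}$ and $y=\ell_kW$. Since $\varphi*\psi_k*\rho_{k+1}^W=\rho_i^W$, this gives
\[
\E f(Y_k+a\ell_k\Theta)\le\E H(\rho^W_{k+1})-\E H(\rho_i^W)=H_{k+1}+J_{k+1}-H_i-J_i.
\]
Comparing with \eqref{f1}, we get \eqref{step}.

By \eqref{short} with $A=1$ we have $K_i(2^{-j}a)\le CR_i$. Sum \eqref{step} over $j\le k\le n$. The terms $J_{k+1}-J_{k-j}$ telescope, and their sum is at most $(j+1)\sup_lJ_l$. For $k<j$ we use $K_k(a)\le\log\|m_k\|_\infty-H_k\le C(k+1)$. Altogether,
\[
\sum_{k=1}^nK_k(a)\le C\sum_{i=0}^nR_i+H_{n+1}+(j+1)\sup_lJ_l+Cj^2.
\]
The lemma follows from \eqref{kap} and \eqref{J}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.ent}]
Substituting $r=a\ell_k$ in \eqref{L}, we have
\[
\ell_k^\al\,\E[D_\Theta\log m_k(Y_k)]=\int_0^\infty\big[K_k(a)-\chi(a\ell_k)\,aM_k\big]\frac{da}{a^{1+\al}}.
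\]
Let $0<a_0\le1<A$, and use \eqref{short} on $(0,A]$. The terms containing $M_k$ add up to $M_k\int_0^Aa^{-\al}da$ if $\al<1$, to $-M_k\int_A^\infty a^{-\al}da$ if $\al>1$, and to zero if $\al=1$. Hence
\begin{equation}\label{split}
\ell_k^\al\,\E[D_\Theta\log m_k(Y_k)]\le-\int_0^{a_0}G_k(a)\frac{da}{a^{1+\al}}+\int_A^\infty K_k(a)\frac{da}{a^{1+\al}}+C_AR_k.
\end{equation}
Since $H_0+\Delta_n\le C$, \eqref{coer} gives $\sum_{k=1}^nG_k(a)\ge(ca^2-Ca^4)H_{n+1}-Ca^2$ for $a\le1$. We can therefore fix $a_0$ and $c_0>0$, independent of $A$, so that the first terms on the right of \eqref{split} sum to at most $C-c_0H_{n+1}$. By Lemmas \ref{l.kappa} and \ref{l.long},
\[
\sum_{k=1}^n\ell_k^\al\,\E[D_\Theta\log m_k(Y_k)]\le\Big(\frac{1}{\al A^{\al}}-c_0\Big)H_{n+1}+C_A\big(1+\sqrt{H_{n+1}}\big).
\]
Choose $A$ with $\al A^\al\ge2/c_0$ and apply Young's inequality to the last term.
\end{proof}

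\subsection{Conclusion of the proof of Theorem \ref{ABP}}

\begin{lemma}\label{l.log}
For every solution of the martingale problem and every open $O\subset\R^{1+d}$ with $0<|O|<1$,
\[
\E\int_0^21_O(t,X_t)\,dt\le\frac{C}{\log(1/|O|)}.
\]
\end{lemma}

\begin{proof}
For a fixed $t$ let $Z$ be the projection of $X_t$ to $\T^d$. Given $X_t$, let $\Theta$ have the law $\Lambda^{-1}\om(t,X_t)$ on $\bS$, with the remaining mass at $0$. Then \eqref{ZT} holds. Denote the corresponding objects by $m_k(t,\cdot)$ and $H_k(t)$, and let $\mathcal E_k(t):=\E[D_\Theta\log m_k(t,Y_k)]$.

We have $m_k(t,y)=\E\phi_k(y-X_t)$, where $\phi_k$ is the smooth, positive density of $\sum_{j\ge k}\ell_j\zeta_j$ on $\T^d$. By the martingale property $m_k$ is Lipschitz in $t$, and $\partial_tm_k(t,y)=\E[L_{\om(t,X_t)}\phi_k(y-\cdot)(X_t)]$ a.e. Multiply by $\log m_k(t,y)$ and integrate. As $D_\theta$ commutes with convolutions, \eqref{crude} gives
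\[
\Lambda\int_0^2\mathcal E_k(t)\,dt=H_k(2)-H_k(0)\ge-C(k+1).
\]
The series $\sum_k(k+1)\ell_k^\al$ converges. Integrating Proposition \ref{p.ent} in time, we conclude that $\int_0^2H_n(t)\,dt\le C$ for all $n$.

Let $O'$ be the projection of $O\cap((0,2)\times\R^d)$ to $(0,2)\times\T^d$. It is open and $|O'|\le|O|$. The inequality $uv\le u\log u+e^v$, with $u=m_n$ and $v=\log(1/|O|)1_{O'}$, gives $\log(1/|O|)\iint_{O'}m_n\le C$. Since $Y_n\to Z$ a.s., the claim follows from Fatou's lemma.
\end{proof}

A covering argument, in the spirit of the Krylov--Safonov ink spots lemma, improves the logarithm to a power. For a given solution define the probability measure
\begin{equation}\label{occ}
\fm(E):=\E\int_0^\infty e^{-t}1_E(t,X_t)\,dt,\qquad E\subset\R^{1+d}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ABP}]
Let $\vartheta\in(0,2^{-d-2})$ be a constant to be chosen. Take an open set $O$ with $|O|\le\vartheta$ and a compact set $E\subset O$. By continuity, for each $z\in E$ there is $\rho>0$ with $|O\cap Q_\rho(z)|=\vartheta|Q_\rho(z)|$, and necessarily $\rho\le1$. Choose finitely many such pairs $(z_i,\rho_i)$ for which the cylinders $Q_{\rho_i/2}(z_i)$ cover $E$. By the Vitali lemma, $O^*:=\bigcup_iQ_{\rho_i}(z_i)$ satisfies $|O^*|\le C|O|/\vartheta$.

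Put $S_0':=0$. For $n\ge1$ let $S_n$ be the first time $t\ge S'_{n-1}$ at which $(t,X_t)\in E$. If $S_n<\infty$, let $(z,\rho)$ be the first of the chosen pairs with $(S_n,X_{S_n})\in Q_{\rho/2}(z)$, and let $S'_n$ be the next exit time of $(t,X_t)$ from $Q_\rho(z)$. There are finitely many radii and the paths are c\`adl\`ag, so $S_n\to\infty$. Also $S_n'-S_n\le2\rho^\al\le2$.

On $\{S_n<\infty\}$ we use (P2) and rescale by $\rho$ according to (P1). The set $O\cap Q_\rho(z)$ becomes an open set of measure $2^{d+1}\vartheta$. Lemma \ref{l.log} and (P3) give
\[
\E\Big[\int_{S_n}^{S'_n}1_O(t,X_t)\,dt\Bigm|\cF_{S_n}\Big]\le\frac{C\rho^\al}{\log(2^{-d-1}/\vartheta)},\qquad\E[S_n'-S_n\mid\cF_{S_n}]\ge c\rho^\al.
\]
On $[S_n,S_n']$ the factor $e^{-t}$ lies between $e^{-S_n-2}$ and $e^{-S_n}$. So we can fix $\vartheta$, depending only on $d,\al,\lambda,\Lambda$, such that
\[
\fm(E)\le\sum_n\E\int_{S_n}^{S_n'}e^{-t}1_O(t,X_t)\,dt\le\frac12\sum_n\E\int_{S_n}^{S'_n}e^{-t}dt\le\frac12\fm(O^*).
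\]
Let $\varpi(s):=\sup\{\fm(O):O\text{ open},\ |O|\le s\}\le1$. We have shown that $\varpi(s)\le\frac12\varpi(Cs/\vartheta)$ for $s\le\vartheta$. By iteration and outer regularity, $\fm(E)\le C|E|^\gamma$ for all Borel sets $E$, with $\gamma=\gamma(d,\al,\lambda,\Lambda)\in(0,1)$. Thus $\fm$ has a density $g$, and $s|\{g>s\}|\le C|\{g>s\}|^\gamma$ for $s>0$. Together with $\int g=1$ this bounds $g$ in $L^{p'}(\R^{1+d})$ for any fixed $1<p'<1/(1-\gamma)$. H\"older's inequality gives \eqref{Kry}.
\end{proof}

We record the analytic form of the estimate.

\begin{corollary}\label{cor}
Let $\om$ be a time independent field and $B=B(0,1)$. If $u\in C_b^2(\R^d)$ satisfies $L_{\om(x)}u\ge-f$ in $B$ and $u\le0$ outside $B$, then $\sup u\le C\|f\|_{L^p(B)}$.
\end{corollary}

\begin{proof}
By Appendix \ref{a.sel} there is a solution starting at any $x\in B$. Let $S$ be its exit time from $B$. By \eqref{Kry} and (P1), $\E\int_0^{R^\al}|h(X_t)|\,dt\le CR^{\al-d/p}\|h\|_p$. With $h=1_B$ this gives $\bP(S>R^\al)\le1/2$ for a large constant $R$. Iterating with (P2), we get $\E S\le C$ and $\E\int_0^S|f(X_t)|\,dt\le C\|f\|_{L^p(B)}$. Optional stopping completes the proof.
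\end{proof}

\appendix

\section{Irreducibility}\label{a.irr}

\begin{proposition}\label{p.irr}
For any solution of the martingale problem, the measure \eqref{occ} satisfies $\fm(E)>0$ for all Borel sets $E\subset(0,\infty)\times\R^d$ with $|E|>0$.
\end{proposition}

\begin{proof}
First let $E=(t_1,t_2)\times B(y,\rho)$ with $\rho\le1$. We may take $y=0$. Let $f(x)=e^{-N|x|^2}$ with $N$ large. For $|x|\ge\rho$ put $b:=N|x|$ and $v:=2Nr\,\theta\cdot x+Nr^2$, so that $f(x+r\theta)=e^{-v}f(x)$. Splitting the integral in \eqref{L} at $r=1$, we get for all $\si\in\cS$
\[
\frac{L_\si f(x)}{f(x)}\ge\int_{\bS}\int_0^1(e^{-v}-1+v)\frac{dr}{r^{1+\al}}\,\si(d\theta)-C_\rho b.
\]
The integrand is non-negative. Let $c_1:=\lambda/(4\Lambda)$.

If $\al>1$, then by \eqref{ND} the directions with $|\theta\cdot x|\ge c_1|x|$ have mass at least $\lambda/4$. For these directions and $r\in[1/b,2/b]$ we have $|v|\ge2c_1-4/(N\rho^2)\ge c_1$. So the double integral is at least $cb^\al$.

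If $\al\le1$, the inequality in \eqref{NS} holds; for $\al=1$ it follows from \eqref{ND} and the vanishing mean. Hence the directions with $\theta\cdot x\le-c_1|x|$ have mass at least $\lambda/4$. For these directions and $r\in[c_1\rho/2,c_1\rho]$ we have $v\le-c_1rb$. So the double integral is at least $c_\rho b^2$.

In both cases $L_\si f\ge k_Nf$ outside $B(0,\rho)$, where $k_N/N\to\infty$. Choose $R$ with $\bP(|X_{t_1}|\le R)\ge1/2$. If $\fm(E)=0$, Gronwall's inequality gives
\[
1\ge\E f(X_{t_2})\ge e^{k_N(t_2-t_1)}\,\E f(X_{t_1})\ge\tfrac12e^{k_N(t_2-t_1)-NR^2},
\]
which fails for large $N$.

Now let $E$ be general, let $z\in E$ be a density point of $E$, and let $\rho$ be small. By the first part there is $s$ such that $(s,X_s)\in Q_{\rho/2}(z)$ with positive probability. Condition on this event. By (P3), the expected time spent after $s$ in $Q_\rho(z)$ is at least $c\rho^\al$. By Theorem \ref{ABP}, the expected time spent after $s$ in $Q_\rho(z)\setminus E$ is at most $C\rho^\al(|Q_\rho(z)\setminus E|/|Q_\rho(z)|)^{1/p}=o(\rho^\al)$. Hence $\fm(E)>0$.
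\end{proof}

\section{Existence of Markovian families}\label{a.sel}

Let $\Pi(\om)$ be the set of solutions for $\om$ starting at $0$. All these sets lie in one compact set of probability measures on $\cD$.

\emph{The graph of $\Pi$ is closed.} Let $\om_n\to\om$, $\bP_n\in\Pi(\om_n)$ and $\bP_n\to\bP$. The estimate \eqref{Kw}, on any bounded time interval, passes to $\bP$, first for bounded continuous functions and then for Borel ones. For $f\in C_c^\infty(\R^d)$ the uniformly bounded functions $g_n(t,x)=L_{\om_n(t,x)}f(x)$ converge to $g(t,x)=L_{\om(t,x)}f(x)$ locally in measure. Hence they converge in $L^{p_*}((0,T)\times\R^d,w\,dx\,dt)$ for each $T$. Approximate $g$ in this space by a bounded continuous function $\tilde g$. By \eqref{Kw}, replacing $g_n$ or $g$ by $\tilde g$ in the martingale identities causes an error that is small under $\bP_n$, for large $n$, and under $\bP$. So the identities pass to the limit, and $\bP\in\Pi(\om)$.

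For continuous fields the existence of solutions is classical, see \cite[Theorem 4.5.4]{EK} or \cite{Kuhn}. Since $\cS$ is convex and closed, mollification shows that continuous fields are dense in $\Om$. Consequently $\Pi$ is a Borel map with non-empty compact values.

\emph{Selection.} We apply Krylov's procedure \cite{Kry}, \cite[Section 12.2]{SV} to the environment process. For a measure $\bP$ on $\cD$, let $\bP_s$ be the conditional law of $X_{s+\cdot}-X_s$ given $\cF_s$. Call a Borel map $\om\mapsto\Pi'(\om)\subset\Pi(\om)$ with non-empty compact values \emph{consistent} if for all $\om$, $s$ and $\bP\in\Pi'(\om)$:
\begin{enumerate}
\item[(a)] $\bP_s\in\Pi'(\eta_s)$, $\bP$-a.s.;
\item[(b)] replacing $\bP_s$ by any $\cF_s$-measurable kernel with values in $\Pi'(\eta_s)$ gives an element of $\Pi'(\om)$.
\end{enumerate}
By (P1) and (P2), $\Pi$ is consistent. Let $\Pi'$ be consistent, $\beta>0$ and $F\in C_b(\Om)$. The functional $\Psi(\om,\bP):=\E\int_0^\infty e^{-\beta t}F(\eta_t)\,dt$ is jointly continuous, and
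\[
\Psi(\om,\bP)=\E\int_0^se^{-\beta t}F(\eta_t)\,dt+e^{-\beta s}\,\E\Psi(\eta_s,\bP_s).
\]
Let $\Pi''(\om)$ be the set of its maximizers in $\Pi'(\om)$. By the measurable maximum theorem \cite[Theorem 18.19]{AB}, $\Pi''$ is Borel, has non-empty compact values and admits a Borel selector. If $\bP\in\Pi''(\om)$ violated (a) for $\Pi''$, then replacing $\bP_s$ by this selector at $\eta_s$ would increase $\Psi$ within $\Pi'(\om)$. So (a) holds for $\Pi''$. Then (b) holds too, because such replacements leave $\Psi$ unchanged.

Repeat this step along an enumeration of the pairs $(\beta,F)$, with $\beta$ rational and $F$ in a countable measure determining subset of $C_b(\Om)$. The intersection $\Pi_\infty$ of the resulting maps is Borel, has non-empty compact values and satisfies (a). By the uniqueness of Laplace transforms and right continuity, the law of $\eta_t$ is the same under all elements of $\Pi_\infty(\om)$. In view of (a), any Borel selector of $\Pi_\infty$ is a Markovian family.

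\section{Uniqueness for continuous fields}\label{a.uni}

By H\"older's inequality, \eqref{Kry} remains true when $p$ is increased. We take $p>2d/\al$. With $\hat\xi=\xi/|\xi|$, the symbol of $\si\in\cS$ is
\[
q_\si(\xi)=|\xi|^\al\int_{\bS}g(\theta\cdot\hat\xi)\,\si(d\theta),\qquad
g(s)=\begin{cases}c_\al|s|^\al\big(1-i\tan\frac{\pi\al}2\operatorname{sgn}s\big),&\al\ne1,\\[2pt] \frac\pi2|s|+is\log|s|,&\al=1,\end{cases}
\]
where $c_\al>0$, see \cite[Section 14]{Sato}. In particular $\operatorname{Re}q_\si(\xi)\ge c|\xi|^\al$. We metrize $\cS$ by the bounded Lipschitz distance $\rm d$.

\begin{lemma}\label{l.max}
There is a function $\epsilon(\delta)$, tending to $0$ as $\delta\downarrow0$, such that for all $\si_0\in\cS$ and all $u$ with a rapidly decreasing Fourier transform,
\[
\Big\|\sup_{\si\in\cS,\ {\rm d}(\si,\si_0)\le\delta}|L_\si u-L_{\si_0}u|\Big\|_p\le\epsilon(\delta)\,\|(-\Delta)^{\al/2}u\|_p.
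\]
\end{lemma}

\begin{proof}
A dyadic partition of unity gives $g(s)=\sum_{j\ge0}2^{-j\al/2}g_j(2^js)$ on $[-1,1]$, where the $g_j$ are supported in $[-2,2]$ and are uniformly bounded in each $C^n$. For $1/2\le|\theta|\le2$ let $T_{j,\theta}$ be the Fourier multiplier with the symbol $g_j(2^j\theta\cdot\hat\xi)$.

Rotate $\theta$ to the first coordinate axis. We have $|\xi^\beta\partial^\beta\hat\xi_1|\le C_\beta|\hat\xi_1|$ for all multi-indices $\beta$, and $2^j|\hat\xi_1|\le4$ on the support of the symbol. Hence $|\xi^\beta\partial_\xi^\beta[g_j(2^j\theta\cdot\hat\xi)]|\le C_\beta$. By the Marcinkiewicz multiplier theorem \cite[Chapter IV]{St1}, the operators $T_{j,\theta}$ are uniformly bounded in $L^p$.

Each derivative in $\theta$ differentiates $g_j$ and produces a factor $2^j$ and a Riesz transform. So $\|\nabla^n_\theta T_{j,\theta}h\|_p\le C2^{jn}\|h\|_p$ for $n\le2$. Since $p>d$, Morrey's inequality in the variable $\theta$, on balls of radius $2^{-j-1}$, gives
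\[
\Big\|\sup_{\theta\in\bS}\big(|T_{j,\theta}h|+2^{-j}|\nabla_\theta T_{j,\theta}h|\big)\Big\|_p\le C2^{jd/p}\|h\|_p.
\]
For $h=(-\Delta)^{\al/2}u$ we have $L_\si u=-\sum_j2^{-j\al/2}\int T_{j,\theta}h\,\si(d\theta)$. The lemma follows with $\epsilon(\delta)=C\sum_j2^{j(d/p-\al/2)}\min(1,2^j\delta)$.
\end{proof}

Fix $\si_0\in\cS$. Let $(P_t)$ be the semigroup generated by $L_{\si_0}$, and let $\mathcal Gh(t,\cdot):=\int_t^\infty P_{s-t}h(s,\cdot)\,ds$. We use the constant coefficient estimate of Zhang \cite{Zh}:
\begin{equation}\label{maxreg}
\|(-\Delta)^{\al/2}\mathcal Gh\|_{L^p(\R^{1+d})}\le C_{\si_0}\|h\|_{L^p(\R^{1+d})},\qquad h\in C_c^\infty(\R^{1+d}).
\end{equation}
In our setting it has a short proof. The $L^2$ bound follows from Plancherel's theorem. Separating small and large jumps, we write the kernel $\pi$ of $P_1$ as the convolution of a Schwartz function with a probability measure that has a finite moment of order $\al/2$. So $k:=(-\Delta)^{\al/2}\pi$ belongs to $W^{2,1}(\R^d)$, and $\int|x|^{\al/2}|k|\,dx<\infty$. By scaling, the kernel $k_t$ of $(-\Delta)^{\al/2}P_t$ satisfies
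\[
\|\nabla k_t\|_1\lesssim t^{-1-1/\al},\qquad\|\partial_tk_t\|_1=\|L_{\si_0}k_t\|_1\lesssim t^{-2},\qquad\int_{|x|>\rho}|k_t|\,dx\lesssim t^{-1/2}\rho^{-\al/2}.
\]
These bounds give H\"ormander's condition for the cylinders $Q_\rho$. Then \eqref{maxreg} follows from the Calder\'on--Zygmund theorem \cite[Chapter I]{St2}.

Choose $\delta$ with $C_{\si_0}\epsilon(\delta)\le1/2$. Suppose first that the continuous field $\om$ stays within distance $\delta$ of $\si_0$. By Lemma \ref{l.max} and \eqref{maxreg}, the operator $\mathcal Bh:=(L_{\om(t,x)}-L_{\si_0})\mathcal Gh$ has norm at most $1/2$ in $L^p((0,T)\times\R^d)$. Thus the functions $h-\mathcal Bh$, with $h\in C_c^\infty((0,T)\times\R^d)$, are dense in this space. Every solution satisfies
\[
\E\int_0^T(h-\mathcal Bh)(t,X_t)\,dt=\E\,\mathcal Gh(0,X_0).
\]
By Theorem \ref{ABP} and right continuity, the initial law therefore determines the law of each $X_t$. The same is true for every starting time. Uniqueness of the one dimensional distributions for all initial laws implies uniqueness in law \cite[Theorem 4.4.2]{EK}. So the martingale problem for the space-time process $(t,X_t)$ is well-posed.

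Now let $\om$ be any continuous field and $z\in\R^{1+d}$. Composing $\om$ with the projection onto a small closed ball around $z$, we get a field of the above kind, with $\si_0=\om(z)$, that agrees with $\om$ near $z$. By the localization theorem \cite[Theorems 4.6.1 and 4.6.2]{EK}, a martingale problem that has solutions and agrees locally with well-posed problems is well-posed. This completes the proof of Theorem \ref{main}(i).\qed

\end{document}
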